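# A dimension-free Komlós–Major–Tusnády theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple independent random vectors in the unit ball of a Hilbert space with Gaussian vectors so that, in each direction, all partial sums agree to within $O(\log n)$, with exponential tails. The constants are absolute and the covariances are arbitrary. The same method approximates the empirical distribution function of any law on $\mathbb R^d$ by a Brownian bridge at rate $n^{-1/2}(\log n)^d$. For $d\ge3$, the best previous rate known to us is $n^{-1/6}$, up to logarithms. We also determine, up to logarithms, the optimal sup-norm Gaussian coupling error for data in any given compact subset of $\mathbb R^p$.

## 1. Introduction

Kuelbs and Vidyashankar [KV] justify inference for a high-dimensional mean by a central limit theorem for the whole vector in $c_0$. Such a theorem covers every continuous test statistic at once, but theirs gives no rate. The quantitative question is how closely the sum can be *coupled* with a Gaussian vector.

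For probabilities of rectangles, the theory begun in [CCK1] has recently reached rates near $n^{-1/2}$ for arbitrary covariances [LM, CCKK]. These results do not couple the vectors. We address the coupling problem.

### Previous results

Errors are stated for unnormalized sums unless noted otherwise.

*Partial sums.* On the line, Komlós, Major and Tusnády [KMT] obtained the optimal error $\log n$. After work of Sakhanenko and Einmahl, Zaitsev [Z] obtained this order in $\mathbb R^d$, with constants polynomial in $d$ and conditions on the covariances. For a single sum, quadratic Wasserstein bounds are given in [EMZ, Bo, FSWW]. Ruan [Ru] recently proved dimension-free second-moment bounds along the eigenvectors of the covariance. For summands in the Euclidean unit ball, Yurinskii's coupling gives sup-norm error $n^{1/3}$, up to logarithms; see [CMU].

*Empirical distribution functions.* The error is $\log n$ for $d=1$ [KMT]. It is at most $\log^2n$ for the uniform law on the square (Tusnády [T]). For $d\ge3$, the best bounds we know are, up to logarithms, $n^{1/2-1/(2d)}$ for the uniform law [Ma, Ri] and $n^{1/3}$ for every law [DMR]. Beck's lower bounds [Be] for this problem are only polylogarithmic.

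### New results

Throughout, $n\ge2$. The letters $C,c$ denote positive absolute constants unless they carry subscripts.

**Theorem 1.** Let $X_1,\dots,X_n$ be independent centered random vectors in a separable Hilbert space, with $|X_i|\le1$. They can be coupled with independent centered Gaussian vectors $G_i$, with $\operatorname{Cov}G_i=\operatorname{Cov}X_i$, so that the following holds. For every unit vector $u$ and every $k\le n$, the variable $D=\langle u,\sum_{i\le k}(X_i-G_i)\rangle$ satisfies
$$\mathbb E e^{\lambda D}\le e^{C\lambda^2\log n}\qquad(|\lambda|\le c).\tag{1}$$
In particular, for every unit vector $u$ and every $x\ge0$,
$$\mathbb P\Big(\max_{k\le n}\Big|\Big\langle u,\sum_{i\le k}(X_i-G_i)\Big\rangle\Big|>C(\log n+x)\Big)\le e^{-x}.$$

The coupling does not depend on $u$. In $\mathbb R^p$, the expected sup-norm error over all partial sums is therefore $O(\log(np))$.

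An *$F$-bridge* is a centered Gaussian process with covariance $F(y\wedge y')-F(y)F(y')$.

**Theorem 2.** Let $X_1,\dots,X_n$ be i.i.d. in $\mathbb R^d$ with an arbitrary distribution function $F$. Let $F_k$ be the empirical distribution function of the first $k$ observations.

(a) There is a coupling with an $F$-bridge $B$ such that, for all $x\ge0$,
$$\mathbb P\Big(\sup_y|n(F_n-F)(y)-\sqrt nB(y)|>C_d(\log n)^{d-1}(\log n+x)\Big)\le e^{-x}.$$

(b) There is a coupling with independent $F$-bridges $B_i$ such that, for all $x\ge0$,
$$\mathbb P\Big(\max_{k\le n}\sup_y\Big|k(F_k-F)(y)-\sum_{i\le k}B_i(y)\Big|>C_d(\log n)^{d}(\log n+x)\Big)\le e^{-x}.$$

(c) For each $n$ there is an $F$ such that, under every coupling, the supremum in (a) is at least $c_d(\log n)^{d-1}$ with probability at least $1/2$.

For $d=1$, parts (a) and (b) are the two empirical-process theorems of [KMT]. For $d=2$, part (a) contains Tusnády's theorem.

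We next return to high-dimensional data. For a matrix $\mathsf A$, let $\gamma_2(\mathsf A)$ be the least value of $\max_j|u_j|\max_k|v_k|$ over all factorizations $\mathsf A_{jk}=\langle u_j,v_k\rangle$. For a compact set $K\subset\mathbb R^p$ containing $0$, let $\gamma(K,n)$ be the largest $\gamma_2$ of a matrix with at most $n$ columns, all taken from $K$. Put
$$\Delta(K,n)=\sup\ \inf\ \mathbb E\Big\|\sum_{i\le n}(X_i-\mathbb EX_i)-G\Big\|_\infty .$$
The supremum is over independent $K$-valued vectors $X_i$. The infimum is over couplings with a centered Gaussian $G$ having the covariance of the sum. By Kantorovich duality, $\Delta(K,n)/\sqrt n$ is the worst error in the central limit theorem over all test functions that are $1$-Lipschitz in the sup-norm.

**Theorem 3.** For all $K$, $n$ and $p$,
$$c\,\frac{\gamma(K,n)}{\log n}\le\Delta(K,n)\le C\,\gamma(K,n)\sqrt{\log n}\,\log(np).$$
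The lower bound holds already for i.i.d. data.

**Corollary 4.** Let $\mathcal F$ be a countable class of measurable functions bounded by $1$. Suppose its $L^2(Q)$ covering numbers are at most $(A/\epsilon)^\kappa$ for all probability measures $Q$ and all $\epsilon\le1$, where $\kappa>2$. For every law $P$, the process $\sqrt n(P_n-P)$ can be coupled with its Gaussian limit so that the expected uniform error on $\mathcal F$ is at most $C_{A,\kappa}n^{-1/\kappa}\log n$. Uniformly over such classes, the exponent $1/\kappa$ is optimal.

The best general exponent we know of was $1/(6+2\kappa)$; see [CMU].

We treat only bounded summands, and a factor $\log n$ remains between parts (a) and (c) of Theorem 2.

### Outline and credits

The proof has four steps.

1. If a sum already has a Gaussian component, we transport its law through a sequence of scales. The cost is $O(1)$ when third moments are preserved, and has variance $O(\log n)$ otherwise.
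2. We create the Gaussian component in $O(\log n)$ rounds that preserve third moments. A Kadison–Singer partition lets each round use the Gaussian produced by the preceding one.
3. Hypercontractivity makes the errors of these rounds add as if they were independent.
4. A smoothing filter supplies the scales for arbitrary vector-valued partial sums.

Transport bounds through Stein identities and Hermite expansions appear in [Ch, Bo]. Multipliers that match third moments and have a Gaussian component appear in [DZ]. Lemma 9(ii) is the classical analysis of the Widrow–Hoff algorithm [CLW]. Theorem 1 was suggested by Banaszczyk's theorem on signed series [Ba], and our use of $\gamma_2$ follows [MNT].

## 2. Tools

We write $\|\cdot\|_q$ for the $L^q$ norm, $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|\cdot\|_{\rm op}$ for the operator norm. Couplings are extended and composed by sampling from conditional laws.

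**(F1) Moment bounds.** If $Y_i$ are independent centered Hilbert-valued variables with $|Y_i|\le b$ and $\sum\mathbb E|Y_i|^2\le v$, then [P]
$$\Big\|\,\Big|\sum Y_i\Big|\,\Big\|_q\le C(\sqrt{qv}+qb)\qquad(q\ge2).$$
If a centered real variable $D$ satisfies $\|D\|_q\le\sqrt{qv}+q$ for all $q\ge2$, where $v\ge1$, then $\mathbb Ee^{\lambda D}\le e^{C\lambda^2v}$ for $|\lambda|\le c$ [BLM, Theorem 2.3].

**(F2) Gaussian chaos** [J]. Let $Z$ be a standard Gaussian vector. Define $\mathrm{He}_k(T)$, linear in the symmetric $k$-tensor $T$, by
$$e^{\langle h,Z\rangle-|h|^2/2}=\sum_{k\ge0}\mathrm{He}_k(h^{\otimes k})/k!.$$
For $q\ge2$,
$$\|\mathrm{He}_k(T)\|_q\le q^{k/2}\sqrt{k!}\,|T|,\qquad \|\mathrm{He}_2(T)\|_q\le C(\sqrt q\,|T|+q\|T\|_{\rm op}).$$
The second bound is Bernstein's inequality after diagonalizing $T$. If $Z'=(Z+\sqrt2N)/\sqrt3$, with $N$ an independent copy of $Z$, then Nelson's hypercontractive inequality gives
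$$\|\mathbb E[\Phi(Z')\mid Z]\|_4\le\|\Phi(Z')\|_2 .$$

**(F3) Superposition.** Let $(W_s,V_s)$, $0\le s\le1$, be a measurable family of pairs of random vectors in a Euclidean space. Suppose that the law of $W_s$ is weakly continuous in $s$, that $\sup_s\mathbb E|V_s|^2<\infty$, and that
$$\tfrac d{ds}\mathbb E\varphi(W_s)=\mathbb E\langle V_s,\nabla\varphi(W_s)\rangle\qquad(\varphi\in C_c^\infty).$$
Then there is one coupling of $W_0$ and $W_1$ such that, for all $b$ and all $q\ge1$,
$$\|\langle b,W_1-W_0\rangle\|_q\le\sup_s\|\langle b,V_s\rangle\|_q.$$
Indeed, [AGS, Theorem 8.2.1] gives a random integral curve of the field $\mathbb E[V_s\mid W_s=\cdot\,]$ whose marginals are the laws of $W_s$. The bound follows from the inequalities of Minkowski and Jensen.

**(F4) Kadison–Singer partitions.** Let $T_i$ be finitely many positive semidefinite matrices with $\sum T_i\preceq\mathrm{Id}$ and $\operatorname{tr}T_i\le\epsilon$. The indices can be split into two sets, on each of which
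$$\Big\|\sum T_i\Big\|_{\rm op}\le\tfrac12(1+\sqrt{2\epsilon})^2 .$$
This is the theorem of Marcus, Spielman and Srivastava [MSS], in the higher-rank form due to Cohen and Brändén. It follows from [Bw, Theorem 2.1], applied to independent matrices equal to $2T_i\oplus0$ or $0\oplus2T_i$ with equal probability.

## 3. A multiscale transport lemma

Let $w^0,w^1$ be random variables with values in $\{0,1,2\}$. Put
$$\alpha=\mathbb E(w^0)^2-\mathbb E(w^1)^2,\qquad \beta=\mathbb E(w^1)^3-\mathbb E(w^0)^3,$$
and assume $\alpha\ge0$. We write $w_i^0,w_i^1$ for copies of these variables. When a law is specified by a sum, all its ingredients are independent.

Let $E=E_0\oplus\dots\oplus E_{M-1}$ be a Euclidean space. Let $\Pi_m$ be the orthogonal projection onto $E_m$, and put $P_m=\sum_{l\ge m}\Pi_l$. Thus $P_m=0$ for $m\ge M$.

**Lemma 5.** Let $Y_i$ be finitely many independent centered vectors in $E$ with
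$$\Sigma:=\sum_i\operatorname{Cov}Y_i\preceq\mathrm{Id},\qquad |P_mY_i|\le2^{-m}\quad(m\ge0).$$
Let $\Gamma\succeq\sigma^2\mathrm{Id}$, where $\sigma=1/7$. There is a coupling of
$$W_0\sim N(0,\Gamma)+\sum_iw_i^0Y_i,\qquad W_1\sim N(0,\Gamma+\alpha\Sigma)+\sum_iw_i^1Y_i$$
with the following property. Whenever $|\Pi_mb|\le2^{m+1}$ for all $m$, and $2\le q\le4^{m_0}$,
$$\|\langle P_{m_0}b,W_1-W_0\rangle\|_q\le C\big(q+|\beta|\sqrt{qM}\big).$$

**Proof.** *Step 1: the velocity.* Let $\mu_i^0,\mu_i^1$ be the laws of $w_i^0Y_i$ and $w_i^1Y_i$. Put $\lambda_i=\mu_i^1-\mu_i^0$ and $\mu_i^s=\mu_i^0+s\lambda_i$. Take independent variables
$$\zeta_i\sim\mu_i^s,\qquad Z\sim N(0,\mathrm{Id}),\qquad N_s\sim N(0,\Gamma-\sigma^2\mathrm{Id}+s\alpha\Sigma),$$
and let $W_s=\sigma Z+N_s+\sum_i\zeta_i$. Since each $\lambda_i$ has total mass zero,
$$\frac d{ds}\mathbb E\varphi(W_s)=\sum_i\mathbb E\!\int[\varphi(W_s+x-\zeta_i)-\varphi(W_s)]\,\lambda_i(dx)+\frac\alpha2\mathbb E\langle\Sigma,\nabla^2\varphi(W_s)\rangle.\tag{2}$$

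Put $R=R_{m,r}=P_{m+1}+r\Pi_m$ for $0\le r\le1$. Join $0$ to a vector $h$ by the segments $r\mapsto R_{m,r}h$, for $m=M-1,\dots,0$. Integrating $\nabla\varphi$ along this path and using the Gaussian shift formula gives
$$\mathbb E_Z[\varphi(W_s+h)-\varphi(W_s)]=\sum_{k\ge0}\sum_m\int_0^1\mathbb E_Z\Big[\langle\Pi_mh,\nabla\varphi(W_s)\rangle\frac{\mathrm{He}_k((Rh)^{\otimes k})}{k!\,\sigma^k}\Big]dr .$$
The $k$th term is homogeneous of degree $k+1$ in $h$. Hence the terms $k=0,1$ are the Taylor terms $\mathbb E_Z\langle h,\nabla\varphi\rangle$ and $\frac12\mathbb E_Z\langle h^{\otimes2},\nabla^2\varphi\rangle$.

Now take $h=x-\zeta_i$. We have $\int h\,d\lambda_i=0$ and $\int h^{\otimes2}d\lambda_i=-\alpha\operatorname{Cov}Y_i$. So in (2) the terms with $k=0$ vanish, and those with $k=1$ cancel the Hessian term. Therefore (F3) applies with
$$V_s=\sum_{k\ge2}\frac1{k!\,\sigma^k}\sum_m\int_0^1\sum_i\int\Pi_m(x-\zeta_i)\,\mathrm{He}_k\big((R(x-\zeta_i))^{\otimes k}\big)\,\lambda_i(dx)\,dr .$$
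By (F2), this series converges in every $L^q$, uniformly in $s$. Writing $b_m=\Pi_mb$, we have
$$\langle b_m,V_s\rangle=\int_0^1\sum_{k\ge2}\frac{\mathrm{He}_k(T_{m,r,k})}{k!\,\sigma^k}\,dr,\tag{3}$$
where
$$T_{m,r,k}=\sum_i\int\langle b_m,x-\zeta_i\rangle\,(R(x-\zeta_i))^{\otimes k}\lambda_i(dx).$$
These tensors are independent of $Z$.

*Step 2: the summable terms.* Fix $m\ge m_0$ and put $\delta_m=\sqrt q\,2^{-m}\le1$. Let $\nu$ be the sum over $i$ of the images of $(\mu_i^0+\mu_i^1)\otimes\mu_i^s$ under $(x,z)\mapsto x-z$. Then
$$\int hh^{\mathsf T}d\nu\preceq16\,\mathrm{Id},\qquad |Rh|\le|P_mh|\le4\cdot2^{-m}\quad\nu\text{-a.e.}$$

View a unit $k$-tensor $B$ as a map from vectors to $(k-1)$-tensors. Then
$$\int\langle B,(Rh)^{\otimes k}\rangle^2d\nu\le\int|BRh|^2|Rh|^{2k-2}d\nu\le16\,(4\cdot2^{-m})^{2k-2}.$$
Also $\int\langle b_m,h\rangle^2d\nu\le C4^m$. By Cauchy–Schwarz,
$$|\mathbb ET_{m,r,k}|\le C^k2^{-m(k-2)}.\tag{4}$$

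The summands of $T_{m,r,k}$ are independent. Each has norm at most $C^k2^{-mk}$, because $|\langle b_m,h\rangle|\le8$. Their second moments sum to at most $C^k4^{-mk}4^m$. By (F1),
$$\big\|\,|T_{m,r,k}-\mathbb ET_{m,r,k}|\,\big\|_q\le C^k2^{-mk}(\sqrt q\,2^m+q)\le 2C^k2^{-m(k-2)}\delta_m.\tag{5}$$

Remove from (3) the contribution of $\mathbb ET_{m,r,2}$. Apply (F2) conditionally on the $\zeta_i$, and then use (4) and (5). What remains has $L^q$ norm at most
$$Cq\delta_m+\sum_{k\ge3}\frac{C^k}{\sqrt{k!}}\,q\,\delta_m^{k-2}\le C'q\delta_m .$$
The sum of these bounds over $m\ge m_0$ is at most $2C'q$.

*Step 3: the third moment.* We have $\mathbb E\int(x-\zeta_i)^{\otimes3}\lambda_i(dx)=\beta\,\mathbb EY_i^{\otimes3}$. So the removed terms sum to $\beta\,\mathrm{He}_2(U)/(2\sigma^2)$, where
$$U=\sum_{m\ge m_0}\int_0^1\sum_i\mathbb E\big[\langle b_m,Y_i\rangle(R_{m,r}Y_i)^{\otimes2}\big]dr .$$
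For $j\le l$, only the indices $m\le j$ contribute to the block $\Pi_jU\Pi_l$. Repeat the argument for (4), using $|\Pi_lY_i|\le2^{-l}$ for one tensor factor. This gives
$$|\Pi_jU\Pi_l|\le\sum_{m\le j}|b_m|2^{-l}\le4\cdot2^{j-l}.$$
Since $U$ is symmetric, $|U|^2\le CM$, and the Schur test gives $\|U\|_{\rm op}\le C$. Thus $\|\mathrm{He}_2(U)\|_q\le C(\sqrt{qM}+q)$. The lemma follows from (F3). ∎

## 4. An abstract coupling theorem

Let $\mathbb V=\mathbb V_1\oplus\dots\oplus\mathbb V_n$ be a finite-dimensional Euclidean space. Let $\xi_i\in\mathbb V_i$ be independent, bounded and centered, with identity covariance on $\mathbb V_i$. Put $\xi=\sum_i\xi_i$. For $A\subset[n]$, let $1_A$ be the projection onto $\mathbb V_A=\bigoplus_{i\in A}\mathbb V_i$, and write $a_A=1_Aa$. Fix $\epsilon_0=10^{-4}$ and $M=\lceil\log_4n\rceil$.

Call a set $\mathcal A\subset\mathbb V$ *admissible* if, for every nonempty $A\subset[n]$, there are symmetric operators
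$$\mathrm{Id}\succeq Q_0\succeq Q_1\succeq\dots\succeq Q_M=Q_{M+1}=\dots=0$$
on $\mathbb V_A$ such that, for all $m\ge0$, $i\in A$ and $a\in\mathcal A$, almost surely:

- **(A1)** $\langle\xi_i,Q_m\xi_i\rangle\le\epsilon_04^{-m}$;
- **(A2)** $\langle a_A,(\mathrm{Id}-Q_m)a_A\rangle\le4^m$;
- **(A3)** $|\langle a_A,(\mathrm{Id}-Q_m)\xi_i\rangle|\le1$.

We write $Q_m^A$ when the set needs to be specified.

**Theorem 6.** If $\mathcal A$ is admissible, then $\xi$ can be coupled with a standard Gaussian vector $g$ in $\mathbb V$ so that $D=\langle a,\xi-g\rangle$ satisfies (1) for every $a\in\mathcal A$.

For $i\in A$, put $T_i^A=(Q_0^A)^{1/2}1_{\{i\}}(Q_0^A)^{1/2}$. Then
$$\sum_{i\in A}T_i^A\preceq\mathrm{Id},\qquad \operatorname{tr}T_i^A=\mathbb E\langle\xi_i,Q_0^A\xi_i\rangle\le\epsilon_0 .$$
The next lemma uses a Gaussian on one set of indices to change the law on another.

**Lemma 7.** Let $B,I\subset A$, and suppose $\|\sum_{i\in A\setminus B}T_i^A\|_{\rm op}\le7/8$. Let $1/6\le\tau\le1$, and let $g,g'$ be standard Gaussian vectors. There is a coupling of
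$$U_0\sim\sqrt\tau\,g_B+\sum_{i\in I}w_i^0\xi_i,\qquad U_1\sim\sqrt\tau\,g_B+\sqrt\alpha\,g'_I+\sum_{i\in I}w_i^1\xi_i$$
such that, for all $a\in\mathcal A$ and $q\ge2$,
$$\|\langle a,U_0-U_1\rangle\|_q\le C\big(q+|\beta|\sqrt{qM}\big).$$

**Proof.** We turn the $Q_m$ into projections by a Naimark dilation. Put $Q_{-1}=\mathrm{Id}$. Let $E_{-1},\dots,E_{M-1}$ be copies of $\mathbb V_A$, and define
$$Jx=\big((Q_m-Q_{m+1})^{1/2}x\big)_{m=-1}^{M-1}\in E_{-1}\oplus E .$$
Then $J$ is an isometry and $J^*P_mJ=Q_m$.

Let $N$ be an independent centered Gaussian with covariance $\mathrm{Id}-JJ^*$. Put $\widetilde U_k=JU_k+\sqrt\tau N$ for $k=0,1$. Since $J^*N=0$,
$$\langle a,U_k\rangle=\langle Ja_A,\widetilde U_k\rangle .$$
The Gaussian part of $P_0\widetilde U_0$ has covariance
$$\Gamma=\tau\,(P_0-P_0J1_{A\setminus B}J^*P_0).$$
The subtracted operator has the same norm as $1_{A\setminus B}Q_01_{A\setminus B}$, and hence the same norm as $\sum_{i\in A\setminus B}T_i^A$. So $\Gamma\succeq\mathrm{Id}/48$ on $E$.

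Apply Lemma 5 with $Y_i=P_0J\xi_i$, $i\in I$. These vectors satisfy its hypotheses by (A1) and because $J$ is an isometry. We obtain a coupling of $P_0\widetilde U_0$ and $P_0\widetilde U_1$. Extend it to all the underlying variables.

Given $a$ and $q$, choose $m_0$ with $q\le4^{m_0}<4q$. By (A2), $|\Pi_mJa_A|^2\le4^{m+1}$. Hence Lemma 5 gives the required bound for $\langle P_{m_0}Ja_A,\widetilde U_0-\widetilde U_1\rangle$.

The remaining vector $b'=(\mathrm{Id}-P_{m_0})Ja_A$ satisfies $|b'|^2\le4q$ by (A2), and $|\langle b',J\xi_i\rangle|\le1$ by (A3). Also $\operatorname{Cov}\widetilde U_k\preceq5\,\mathrm{Id}$. So (F1) and the Gaussian moment bound give $\|\langle b',\widetilde U_k\rangle\|_q\le Cq$, separately for $k=0$ and $k=1$. ∎

**Lemma 8.** There is a partition $[n]=I_1\cup\dots\cup I_\ell$ with $\ell\le C\log n$ and $|I_\ell|\le1/\epsilon_0$ such that, writing $A_j=I_j\cup\dots\cup I_\ell$,
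$$\Big\|\sum_{i\in A_j\setminus I_{j+1}}T_i^{A_j}\Big\|_{\rm op}\le\frac78\qquad(j<\ell).$$

**Proof.** Put $\rho=0.55$ and $A_1=[n]$. If $|A_j|\le1/\epsilon_0$, set $\ell=j$ and $I_j=A_j$, and stop. Otherwise apply (F4) to
$$T_i^{A_j}\oplus\rho^{-1}T_i^{A_{j-1}}\oplus|A_j|^{-1},\qquad i\in A_j,$$
omitting the middle block when $j=1$. These matrices have trace at most $4\epsilon_0$. Their sum is at most $\mathrm{Id}$; for the middle block, this is ensured by the preceding split.

Since $\frac12(1+\sqrt{8\epsilon_0})^2<\rho$, we obtain a partition $A_j=I_j\cup A_{j+1}$ on each part of which the sum has norm at most $\rho$. The scalar block gives $|A_{j+1}|\le\rho|A_j|$, so $\ell\le C\log n$.

Finally, $A_j\setminus I_{j+1}=I_j\cup A_{j+2}$, where $A_{\ell+1}=\emptyset$. The sum of $T_i^{A_j}$ over $I_j$ has norm at most $\rho$. The sum over $A_{j+2}$ has norm at most $\rho^2$, by the middle block of the next split. Since $\rho+\rho^2<7/8$, the lemma follows. ∎

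**Proof of Theorem 6.** Let $w$ equal $2$ with probability $1/8$, and $0$ otherwise. Then $\mathbb Ew^2=1/2$ and $\mathbb Ew^3=1$. We first couple $\xi$ with $\eta+g^*/\sqrt2$, where $\eta\sim\sum_iw_i\xi_i$ and $g^*$ is a standard Gaussian independent of $\eta$.

*The rounds.* We treat the blocks in the order $j=\ell,\dots,1$. Below, $Z_j,Z'_j,Z''_j,\widetilde Z_j,N_j$ are standard Gaussians in $\mathbb V_{I_j}$.

In round $\ell$, draw $\eta_{I_\ell}$ and $Z_\ell$ independently of each other and of $\xi$. Put
$$D_\ell=\xi_{I_\ell}-\eta_{I_\ell}-Z_\ell/\sqrt2 .$$

In round $j<\ell$, draw a fresh $N_{j+1}$ and put
$$Z'_{j+1}=\frac{Z_{j+1}+\sqrt2N_{j+1}}{\sqrt3},\qquad Z''_{j+1}=\frac{\sqrt2Z_{j+1}-N_{j+1}}{\sqrt3}.$$
These two vectors are independent, and $Z_{j+1}/\sqrt2=Z'_{j+1}/\sqrt6+Z''_{j+1}/\sqrt3$.

Apply Lemma 7 with $A=A_j$, $B=I_{j+1}$, $I=I_j$, $\tau=1/6$, $w^0=1$ and $w^1=w$. Here $\alpha=1/2$ and $\beta=0$. The coupling defines a Markov kernel
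$$(Z'_{j+1},\xi_{I_j})\longmapsto(\widetilde Z_{j+1},\eta_{I_j},Z_j),$$
whose three outputs are independent of one another and have the stated laws. Run this kernel with fresh randomness, and put
$$D_j=(Z'_{j+1}-\widetilde Z_{j+1})/\sqrt6+\xi_{I_j}-\eta_{I_j}-Z_j/\sqrt2 .$$

After round $j$, the following variables are mutually independent:
$$\xi_{I_l}\ (l<j),\qquad \eta_{I_l}\ (l\ge j),\qquad Z_j,\qquad Z''_l,\ \widetilde Z_l\ (l>j).$$
This holds by induction, because the inputs of each kernel are independent of all the variables that are retained. Consequently
$$\sum_jD_j=\xi-\eta-\frac{g^*}{\sqrt2},\qquad\text{where}\quad \frac{g^*}{\sqrt2}=\frac{Z_1}{\sqrt2}+\sum_{j\ge2}\Big(\frac{Z''_j}{\sqrt3}+\frac{\widetilde Z_j}{\sqrt6}\Big),$$
and $(\eta,g^*)$ has the required law.

*Adding the errors.* Fix $a\in\mathcal A$. Each $\langle a,D_j\rangle$ is centered and has $L^q$ norm at most $Cq$. For $j<\ell$ this is Lemma 7. For $j=\ell$ it follows from $|I_\ell|\le1/\epsilon_0$ and (A3) with $m=M$. By (F1),
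$$\|e^{\lambda\langle a,D_j\rangle}\|_4\le e^{C\lambda^2}\qquad(|\lambda|\le c).$$

Put $\Phi_0=1$ and
$$\Phi_j=\mathbb E\Big[\exp\Big(\lambda\sum_{l\le j}\langle a,D_l\rangle\Big)\,\Big|\,Z'_{j+1}\Big],$$
with no conditioning when $j=\ell$. The errors $D_{j-1},\dots,D_1$ depend on rounds $\ell,\dots,j$ only through $Z'_j$. Also, $N_j$ is independent of those rounds. Hence
$$\Phi_j=\mathbb E\Big[e^{\lambda\langle a,D_j\rangle}\,\mathbb E[\Phi_{j-1}\mid Z_j]\,\Big|\,Z'_{j+1}\Big].$$
The inequalities of Jensen, Hölder and Nelson now give
$$\|\Phi_j\|_2\le\|e^{\lambda\langle a,D_j\rangle}\|_4\,\|\mathbb E[\Phi_{j-1}\mid Z_j]\|_4\le e^{C\lambda^2}\|\Phi_{j-1}\|_2 .$$
Since $\ell\le C\log n$, the variable $\langle a,\xi-\eta-g^*/\sqrt2\rangle$ satisfies (1).

*Removing the third moment.* Apply Lemma 7 once more, with $A=B=I=[n]$, $\tau=1/2$, $w^0=w$ and $w^1=0$. It couples $\eta+g^*/\sqrt2$ with a standard Gaussian $g$. The error in direction $a$ is centered and has $L^q$ norm at most $C(q+\sqrt{qM})$. By (F1), it satisfies (1). Compose the two couplings and apply Cauchy–Schwarz. ∎

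## 5. Partial sums are admissible

Let $H,\mathbb W_1,\dots,\mathbb W_N$ be Euclidean spaces, and let $R_k:\mathbb W_k\to H$ be linear contractions. For $z=(\theta_0,y)\in H\oplus\bigoplus_k\mathbb W_k$ and $t\ge1$, define
$$\theta_k=\theta_{k-1}+R_ky_k,\qquad (Lz)_k=R_k^*\theta_{k-1},\qquad \Omega_t(z)=t|\theta_0|^2+t^2|y|^2 .$$

**Lemma 9.**

(i) For every $z$, we have $\max_k|\theta_k|^2\le\frac2t\big(|Lz|^2+\Omega_t(z)\big)$.

(ii) Let $|u|\le1$, $0\le l\le N$ and $f=(1_{\{k\le l\}}R_k^*u)_k$. There is a $z$ with $|f-Lz|^2+\Omega_t(z)\le3t$ and $\max_k|\theta_k|\le1$.

**Proof.** Expanding the square gives
$$|\theta_k|^2\le|\theta_{k-1}|^2+2\langle(Lz)_k,y_k\rangle+|y_k|^2.\tag{6}$$
Summing, we get $|\theta_k|^2\le|\theta_0|^2+|Lz|^2/t+(t+1)|y|^2$. This proves (i).

For (ii), take $\theta_0=u$. Put $y_k=0$ for $k\le l$, and define recursively $y_k=-(Lz)_k/t$ for $k>l$. For $k>l$, (6) gives $|\theta_k|^2\le|\theta_{k-1}|^2-|(Lz)_k|^2/t$. Hence $|\theta_k|\le1$ for all $k$, and
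$$|f-Lz|^2=t^2|y|^2=\sum_{k>l}|(Lz)_k|^2\le t.$$
Adding $t|\theta_0|^2\le t$ proves (ii). ∎

**Lemma 10.** In the setting of Section 4, suppose $|\langle a,\xi_i\rangle|\le C$ for all $a\in\mathcal A$ and all $i$. Suppose that for each nonempty $A$ there is a linear map $z\mapsto\mathcal Lz\in\mathbb V_A$, defined on a space of pairs $z=(\theta_0,y)$ as above, with the following properties. For $1\le t\le|A|$, writing $\mathcal E_t(z)=|\mathcal Lz|^2+\Omega_t(z)$:

(i) almost surely, $\langle\mathcal Lz,\xi_i\rangle^2\le C\mathcal E_t(z)/t$ for all $z$ and all $i\in A$;

(ii) for each $a\in\mathcal A$ there is a $z$ with $|a_A-\mathcal Lz|^2+\Omega_t(z)\le Ct$ and $|\langle\mathcal Lz,\xi_i\rangle|\le C$ for all $i\in A$.

Then $c\mathcal A$ is admissible.

**Proof.** Let $\Lambda_t$ be the matrix of the quadratic form $\Omega_t$. Put
$$Q(t)=\mathcal L(\mathcal L^*\mathcal L+\Lambda_t)^{-1}\mathcal L^*\qquad(1\le t\le|A|),$$
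and $Q(t)=0$ for $t>|A|$. For $t\le|A|$,
$$\langle x,Q(t)x\rangle=\sup_{z\ne0}\frac{\langle x,\mathcal Lz\rangle^2}{\mathcal E_t(z)} .$$
So $0\preceq Q(t)\preceq\mathrm{Id}$, the family $Q(t)$ is decreasing, and $\langle\xi_i,Q(t)\xi_i\rangle\le C/t$ by (i).

For $t\le|A|$, the minimum of $|a_A-\mathcal Lz|^2+\Omega_t(z)$ equals $\langle a_A,(\mathrm{Id}-Q(t))a_A\rangle$. By (ii), this is at most $Ct$.

The minimizer $z^*$ satisfies $\mathcal Lz^*=Q(t)a_A$, and the value at any $z$ exceeds the minimum by $\mathcal E_t(z-z^*)$. For the $z$ in (ii), it follows that $\mathcal E_t(z-z^*)\le Ct$. By (i), $|\langle\mathcal L(z-z^*),\xi_i\rangle|\le C$. Therefore
$$|\langle a_A,(\mathrm{Id}-Q(t))\xi_i\rangle|=|\langle a_A-\mathcal Lz+\mathcal L(z-z^*),\xi_i\rangle|\le3C .$$

For $t>|A|$, all three bounds are immediate, since $|a_A|^2=\sum_{i\in A}\mathbb E\langle a,\xi_i\rangle^2\le C^2t$. Take $Q_m=Q(C_04^m)$ for a large absolute constant $C_0>1$, and scale $\mathcal A$ by a small absolute constant. ∎

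**Proof of Theorem 1.** First suppose the Hilbert space is finite-dimensional. Let $\mathbb V_i$ be a copy of the range of $\operatorname{Cov}X_i$, and let $R_i=(\operatorname{Cov}X_i)^{1/2}$ on $\mathbb V_i$. Then $R_i$ is a contraction, and $X_i=R_i\xi_i$ with $\xi_i$ as in Section 4. Let
$$\mathcal A=\big\{(1_{\{i\le k\}}R_i^*u)_i:\ |u|\le1,\ k\le n\big\}.$$
For each $A$, take $\mathcal L=L$, built from $(R_i)_{i\in A}$ in increasing order. Each $\langle Lz,\xi_i\rangle$ has the form $\langle\theta_k,X_i\rangle$. So Lemma 9 verifies the hypotheses of Lemma 10. Theorem 6 then gives (1), with $G_i=R_ig_i$.

In infinite dimensions, apply this to increasing finite-dimensional projections. Both marginals converge weakly, so the couplings are tight. By lower semicontinuity, (1) holds for any limit coupling.

The tail bound follows from Markov's inequality and a union bound over $k$. ∎

For Theorem 2(a) we need a version in which the observations arrive at random times.

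**Proposition 11.** Let $\chi_1,\dots,\chi_n$ be i.i.d. with law $\pi$ on $[N]$. Let $v_1,\dots,v_N$ lie in a Euclidean unit ball. There is a coupling with a centered Gaussian process $\mathbb G$, with covariance $n\operatorname{Cov}_\pi(f,f')$, such that
$$D=\sum_i\big(f(\chi_i)-\pi f\big)-\mathbb G(f)$$
satisfies (1) for every function $f(k)=1_{\{k\le l\}}\langle u,v_k\rangle$ with $|u|\le1$ and $l\le N$.

**Proof.** By splitting atoms into consecutive ones and deleting null atoms, we may assume $0<\pi_k\le1/n$. Replacing $v_k$ by $(v_k,1)/\sqrt2$ changes only the constants. So we may also assume there is a vector $e$ with $|e|=\sqrt2$ and $\langle e,v_k\rangle=1$ for all $k$.

Let each $\mathbb V_i$ be the mean-zero subspace of $L^2(\pi)$, and define $\xi_i$ by $\langle h,\xi_i\rangle=h(\chi_i)$. Let $\mathcal A$ consist of the vectors $(f-\pi f,\dots,f-\pi f)$, with $f$ as in the statement.

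For $|A|=s$, use Lemma 9 with $\mathbb W_k=\mathbb R$ and $R_k=\sqrt{s\pi_k}\,v_k$. Put
$$h_z(k)=\langle\theta_{k-1},v_k\rangle,\qquad \mathcal Lz=(h_z-\pi h_z)_{i\in A}.$$
Then $|Lz|^2=s\,\pi(h_z^2)$ and $|\mathcal Lz|^2=s\operatorname{Var}_\pi h_z$. Centering does not increase the $L^2$ norm and at most doubles the sup-norm. So Lemma 9(ii) gives condition (ii) of Lemma 10.

To check condition (i), let $1\le t\le s$ and put $r=(\mathcal E_t(z)/t)^{1/2}$. Let $l$ be the least index with $s\sum_{k\le l}\pi_k\ge t$. For $k\le l$, Cauchy–Schwarz gives
$$|h_z(k)|\le|\theta_0|+\sum_{j<l}\sqrt{s\pi_j}\,|y_j|\le|\theta_0|+\sqrt t\,|y|\le2r .$$
Since $s\operatorname{Var}_\pi h_z\le tr^2$, some $k\le l$ has $|h_z(k)-\pi h_z|\le r$. Hence $|\pi h_z|\le3r$.

Now $z'=(\theta_0-(\pi h_z)e,\,y)$ satisfies $h_{z'}=h_z-\pi h_z$ and $|Lz'|^2+\Omega_t(z')\le Ctr^2$. Lemma 9(i) gives $\max_k|h_z(k)-\pi h_z|\le Cr$, which is condition (i).

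Apply Theorem 6, and put $\mathbb G(f)=\sum_i\langle f-\pi f,g_i\rangle$. ∎

## 6. Proof of Theorem 2(a) and (b)

By Sklar's theorem, we can write the coordinates of $X_1$ as $Q_j(U_j)$, where $Q_j$ is the $j$th marginal quantile function and $U$ has uniform marginals. Each event $\{X_1\le y\}$ is then a lower-orthant event for $U$. So we may assume that $F$ has uniform marginals on $[0,1]$.

*The grid.* Put $\bar X_i=\lceil nX_i\rceil\in[n]^d$ and $r=1+\lceil\log_2n\rceil$. Consider the dyadic subintervals of $[2^{r-1}]$. Each point lies in $r$ of them, and each initial segment is a disjoint union of at most $r$ of them. Thus
$$1_{\{x\le j\}}=\langle u_j,v_x\rangle\quad(x,j\in[n]),\qquad |u_j|^2,\ |v_x|^2\le r .$$
Tensor products give the same factorization on $[n]^m$, with squared norms at most $r^m$.

For (a), order $[n]^d$ by the last coordinate, and factorize the first $d-1$ coordinates. Every lower-orthant indicator is then $r^{d-1}$ times a function of the form in Proposition 11. A union bound over the $n^d$ grid points proves (a) on the grid.

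For (b), factorize all $d$ coordinates, and apply Theorem 1 to
$$\frac{v_{\bar X_i}-\mathbb Ev_{\bar X_i}}{2r^{d/2}} .$$
A union bound proves (b) on the grid.

In both cases, extend the discretized observations to the $X_i$, and the Gaussian grid values to continuous bridges, by conditional sampling. All the processes vanish at points having a zero coordinate.

*Between grid points.* Rounding $y$ down to the grid changes $kF(y)$ by at most $d$. It changes $kF_k(y)$ by at most the number of observations in $d$ coordinate slabs of width $1/n$. Each slab count $S$ is binomial with mean $1$, so $\mathbb Ee^S\le e^{e-1}$. There are $dn$ slabs. Hence the change is at most $C_d(\log n+x)$, uniformly in $y$ and $k$, with probability at least $1-e^{-x}$.

The processes $\sqrt nB$ and $\sum_{i\le k}B_i$ have increment variances at most $n\sum_j|y_j-y'_j|$. On one grid cell, their expected oscillation is at most $C_d$ by Dudley's bound, and their increment variances are at most $d$. Gaussian concentration and a union bound over cells and $k$ bound all oscillations by $C_d\sqrt{\log n+x}$, with probability at least $1-e^{-x}$.

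Adding the three errors and enlarging $C_d$ proves (a) and (b). ∎

## 7. The optimal sup-norm coupling

### The upper bound in Theorem 3

By discretizing and passing to a weak limit of couplings, we may assume $K$ is finite. Let $\mathsf A$ be the matrix whose columns are the points of $K$. If $\mathsf A_{jx}=\langle u_j,v_x\rangle$, apply Theorem 1 to the rescaled vectors $v_{X_i}-\mathbb Ev_{X_i}$. This gives
$$\Delta(K,n)\le C\gamma_2(\mathsf A)\log(np).\tag{7}$$
It remains to pass from all columns to subsets of $n$ columns. Normalize so that $\gamma(K,n)=1$. Then $|\mathsf A_{jx}|\le1$. Put $\Lambda=\sqrt{1+\log n}$.

**Lemma 12.** For every probability measure $P$ on $K$, we can write $\mathsf A_{jx}=\langle u_j,v_x\rangle+r_j(x)$ so that $|u_j|^2$, $|v_x|^2$ and $nP(r_j^2)$ are all at most $6\Lambda$.

**Proof.** These quantities are convex functions of the Gram matrix of the family $(u_j,v_x)$. By the minimax theorem, it suffices to find, for any probability vectors $\mu$ on $[p]$ and $\omega_0$ on $K$, a family with
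$$\sum_j\mu_j\big(|u_j|^2+nP(r_j^2)\big)+\sum_x\omega_0(x)|v_x|^2\le5\Lambda.\tag{8}$$

Put $\omega=(\omega_0+P)/2$. Let $s_1\ge s_2\ge\cdots$ be the singular values of the matrix $(\sqrt{\mu_j}\,\mathsf A_{jx}\sqrt{\omega(x)})$, with singular vectors $\phi_l,\psi_l$. Take
$$u_j=\big(\sqrt{s_l/\mu_j}\,\phi_l(j)\big)_{l\le n},\qquad v_x=\big(\sqrt{s_l/\omega(x)}\,\psi_l(x)\big)_{l\le n},$$
using the zero vector where a weight vanishes. The left side of (8) is then at most
$$3\sum_{l\le n}s_l+2n\sum_{l>n}s_l^2 .$$
By Cauchy–Schwarz, it suffices to prove $\sum_l\min(l,n)s_l^2\le1$.

View the columns as elements of $L^2(\mu)$. Choose $x_1,\dots,x_n\in K$ successively, each at the greatest possible distance $d_k$ from the span of its predecessors. This maximum is at least the $\omega$-average, so the Eckart–Young theorem gives $d_k^2\ge\sum_{l\ge k}s_l^2$.

Let $e_k$ be the corresponding Gram–Schmidt vectors, with $e_k=0$ if $d_k=0$. Since $\gamma(K,n)=1$, we can write $x_k(j)=\langle\bar u_j,\bar v_k\rangle$ with all norms at most $1$. Then $d_k=\langle\bar v_k,\sum_j\mu_je_k(j)\bar u_j\rangle$. Bessel's inequality gives
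$$\sum_l\min(l,n)s_l^2\le\sum_{k\le n}d_k^2\le\sum_j\mu_j|\bar u_j|^2\le1,$$
as required. ∎

Apply Lemma 12 with $P$ equal to the average law of the $X_i$. By Theorem 1, the factorized part can be coupled with expected error at most $C\Lambda\log(np)$. Extend the Gaussian vectors so that they have the covariances of the pairs $(v_{X_i},r(X_i))$.

Each coordinate of the centered residual sum has variance at most $6\Lambda$, and its summands are bounded by $C\Lambda$. By (F1) with $q=2+\log p$, its expected sup-norm is at most $C\Lambda\log(np)$. The same bound holds for its Gaussian counterpart. This proves the upper bound. ∎

### The lower bounds

We adapt the volume argument of [LSV]. Let $x_1,\dots,x_k\in K$, with $k\le n$. Suppose some $k$ rows of these columns form an invertible matrix $\mathsf B$. Let the $X_i$ be i.i.d., equal to each $x_l$ with probability $1/(2k)$ and to $0$ otherwise.

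In these $k$ coordinates, the centered sum lies in a fixed translate of $\mathsf B\mathbb Z^k$. The Gaussian has the form $\mathsf BZ$, where
$$\operatorname{Cov}Z=n\Big(\frac{\mathrm{Id}}{2k}-\frac{\mathbf 1\mathbf 1^{\mathsf T}}{4k^2}\Big)\succeq\frac14\mathrm{Id}.$$
The density of $N(0,1/4)$ modulo $1$ is at most $2$. Hence the density of $Z$ modulo $\mathbb Z^k$ is at most $2^k$.

The set $\mathsf B^{-1}[-t,t]^k$ has volume $(2t)^k/|\det\mathsf B|$. So under every coupling, the sup-norm error is at most $t$ with probability at most $(4t)^k/|\det\mathsf B|$. Therefore
$$\mathbb P\big(\text{error}\ge\tfrac18|\det\mathsf B|^{1/k}\big)\ge\tfrac12.\tag{9}$$

Matoušek, Nikolov and Talwar [MNT] proved that every matrix $\mathsf A$ of rank $r\ge1$ has a $k\times k$ submatrix $\mathsf B$, for some $k$, with
$$|\det\mathsf B|^{1/k}\ge c\,\gamma_2(\mathsf A)/\log(2r).$$
Together with (9), this completes the proof of Theorem 3. ∎

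**Proof of Theorem 2(c).** The incidence matrix of lower orthants on $[N]^d$ has $\gamma_2\ge c_d(\log 2N)^d$ [MNT]. Take $N=\lfloor n^{1/d}\rfloor$, and represent the zero column by the point $(N+1,\dots,N+1)$. The preceding argument gives the claim. ∎

**Proof of Corollary 4.** Constants here depend on $A$ and $\kappa$. Take an $n^{-1/\kappa}$-net of $\mathcal F$ in $L^2(P)$, of size $p\le Cn$. Replace each function by its nearest net point. By the local maximal inequality [CCK2, Corollary 5.1] and Dudley's bound, this changes the two normalized processes, in expected sup-norm, by at most
$$C\big(n^{-1/\kappa}\sqrt{\log n}+n^{-1/2}\log n\big).$$

Let $\mathsf A$ be the matrix of values of the net functions on any finite set of points. The minimax argument of Lemma 12, without truncation, gives $\gamma_2(\mathsf A)\le\max_{\mu,\omega}\sum_ls_l$.

In $L^2(\omega)$, every row lies within $Ck^{-1/\kappa}$ of one of $k$ functions. So $\sum_{l>k}s_l^2\le Ck^{-2/\kappa}$ for all $k\ge1$. Since also $s_1\le1$, we get $s_l\le Cl^{-1/2-1/\kappa}$. Summing over $l\le p$ gives $\gamma_2(\mathsf A)\le Cn^{1/2-1/\kappa}$. Now (7), after discretization, gives the upper bound.

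For optimality, let $k$ be a power of two in $(n/2,n]$. Take as functions the rows of $k^{-1/\kappa}\mathsf H_k$, where $\mathsf H_k$ is a Hadamard matrix. This class satisfies the covering condition with $A=2$. Its matrix has $|\det|^{1/k}=k^{1/2-1/\kappa}$. By (9), the expected normalized error is at least $cn^{-1/\kappa}$ for a suitable $P$. ∎

## References

- [AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
- [Ba] W. Banaszczyk, On series of signed vectors and their rearrangements, *Random Structures Algorithms* 40 (2012).
- [Be] J. Beck, Lower bounds on the approximation of the multivariate empirical process, *Z. Wahrsch. Verw. Gebiete* 70 (1985).
- [BLM] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford, 2013.
- [Bo] T. Bonis, Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem, *Probab. Theory Related Fields* 178 (2020).
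- [Bw] M. Bownik, On Akemann–Weaver conjecture, arXiv:2303.12954.
- [CCK1] V. Chernozhukov, D. Chetverikov, K. Kato, Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors, *Ann. Statist.* 41 (2013).
- [CCK2] V. Chernozhukov, D. Chetverikov, K. Kato, Gaussian approximation of suprema of empirical processes, *Ann. Statist.* 42 (2014).
- [CCKK] V. Chernozhukov, D. Chetverikov, K. Kato, Y. Koike, Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions, arXiv:2611.21474.
- [Ch] S. Chatterjee, A new approach to strong embeddings, *Probab. Theory Related Fields* 152 (2012).
- [CLW] N. Cesa-Bianchi, P. Long, M. Warmuth, Worst-case quadratic loss bounds for prediction using linear functions and gradient descent, *IEEE Trans. Neural Networks* 7 (1996).
- [CMU] M. Cattaneo, R. Masini, W. Underwood, Higher-order Yurinskii coupling, arXiv:2611.41795.
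- [DMR] J. Dedecker, F. Merlevède, E. Rio, Strong approximation of the empirical distribution function for absolutely regular sequences in $\mathbb R^d$, *Electron. J. Probab.* 19 (2014).
- [DZ] H. Deng, C.-H. Zhang, Beyond Gaussian approximation: bootstrap for maxima of sums of independent random vectors, *Ann. Statist.* 48 (2020).
- [EMZ] R. Eldan, D. Mikulincer, A. Zhai, The CLT in high dimensions: quantitative bounds via martingale embedding, *Ann. Probab.* 48 (2020).
- [FSWW] X. Fang, Z.-Y. Su, J. Wang, X. Wang, Sharp fourth-moment Wasserstein CLT bounds, arXiv:2610.35354.
- [J] S. Janson, *Gaussian Hilbert Spaces*, Cambridge, 1997.
- [KMT] J. Komlós, P. Major, G. Tusnády, An approximation of partial sums of independent RV's and the sample DF, I and II, *Z. Wahrsch. Verw. Gebiete* 32 (1975) and 34 (1976).
- [KV] J. Kuelbs, A. N. Vidyashankar, Asymptotic inference for high-dimensional data, *Ann. Statist.* 38 (2010).
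- [LM] M. Lopes, R. Masini, High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance, arXiv:2611.17923.
- [LSV] L. Lovász, J. Spencer, K. Vesztergombi, Discrepancy of set-systems and matrices, *European J. Combin.* 7 (1986).
- [Ma] P. Massart, Strong approximation for multivariate empirical and related processes, via KMT constructions, *Ann. Probab.* 17 (1989).
- [MNT] J. Matoušek, A. Nikolov, K. Talwar, Factorization norms and hereditary discrepancy, *Int. Math. Res. Not.* (2020).
- [MSS] A. Marcus, D. Spielman, N. Srivastava, Interlacing families II, *Ann. of Math.* 182 (2015).
- [P] I. Pinelis, Optimum bounds for the distributions of martingales in Banach spaces, *Ann. Probab.* 22 (1994).
- [Ri] E. Rio, Local invariance principles and their application to density estimation, *Probab. Theory Related Fields* 98 (1994).
- [Ru] Y. Ruan, Simultaneous coordinate-wise Wasserstein central limit theorem in high dimensions, arXiv:2611.33258.
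- [T] G. Tusnády, A remark on the approximation of the sample DF in the multidimensional case, *Period. Math. Hungar.* 8 (1977).
- [Z] A. Yu. Zaitsev, Multidimensional version of the results of Komlós, Major and Tusnády for vectors with finite exponential moments, *ESAIM Probab. Statist.* 2 (1998).
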